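\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tg}{\mathfrak t}

\begin{document}

\title[Frobenius-affine actions]{Frobenius-affine actions and finite groups of automorphisms of the formal $p$-adic disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $k$ be an algebraically closed field of characteristic $p>0$. A \emph{local action} of a finite group $G$ is a faithful action of $G$ on $k[[t]]$ by $k$-automorphisms. It \emph{lifts} if it is the reduction of an action on the formal disc $\Spec R[[t]]$, for some discrete valuation ring $R$ finite over $W(k)$. Local actions arise from the stabilizers of points on smooth curves. A curve lifts to characteristic zero together with a finite group of automorphisms exactly when all these local actions lift.

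Green and Matignon \cite{GM2} studied the automorphisms of order $p$ of the formal disc, and Henrio \cite{He} determined which Hurwitz trees come from them. Every local action is now known to lift when $G$ is cyclic (Obus--Wewers \cite{OW}, Pop \cite{Po}), when $G$ is $A_4$ or dihedral of order $8$ and $p=2$ \cite{O1,We}, and when $G$ is dihedral of order $2p^n$ with $p$ odd (\cite{BW} and the preprints \cite{KR,Ha}). For most other groups some actions fail to lift, and what is known in general consists of obstructions \cite{Be,BrW,CGH}. The positive results concern particular groups, such as Matignon's examples for $(\mathbb Z/p)^n$ \cite{Ma} and Pagot's theorem for $(\mathbb Z/2)^3$ \cite{Pa}. We know of no published criterion which, for an arbitrary $p$-group, shows that a given action lifts.

In this article we give such a criterion, for all finite groups. Let $q=p^N$. We say that a local action is \emph{Frobenius-affine of level $N$} if it fixes a Laurent series in which the first exponent not divisible by $q$ is congruent to $1$ modulo $q$. Equivalently, in a suitable parameter every element of $G$ has the form $t\mapsto a(t^q)\,t+b(t^q)$. This is an equivariant and local form of the Frobenius-affine structures of Hoshi and Wakabayashi \cite{Ho,Wa}.

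The first part recalls how liftability specializes. It also contains the key new step, Proposition \ref{frob}, which puts Frobenius powers of additive cocycles into a form that survives every deformation. The second part defines Frobenius-affine actions and shows that they exist for every possible group and level. In the third part we prove the following \textbf{Lifting theorem}, in which $\tg$ is the tangent line of $\Spec k[[t]]$ at its closed point.

\medskip
{\it Let $G$ be a finite group whose Sylow $p$-subgroup has order $p^n$. A local action of $G$ which is Frobenius-affine of level $N=(n+1)(n+2)/2$ lifts if and only if it satisfies the condition

\smallskip
\noindent $[T]$\quad $H^1(H,\tg)\neq0$ for every non-cyclic subgroup $H$ of $G$.

\smallskip
\noindent In particular, it always lifts if $G$ is a $p$-group.}
\medskip

In the last part we show that, for a $p$-group, the hypothesis can be dropped for the last step of the extension if that step is sufficiently ramified.

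\medskip
{\it Let $L/K$ be a Galois extension of $K=k((x))$ of degree $p^n$, and let $\bar L/K$ be a Galois subextension of degree $p^{n-1}$ which is Frobenius-affine of level $N$. If the different of $L/K$ is divisible by the $10p^N$-th power of that of $\bar L/K$, then $L/K$ lifts.}
\medskip

Both proofs deform the action in characteristic $p$ until its stabilizers become cyclic. The use of such deformations is due to Pop \cite{Po} and appears also in \cite{O1,We,KR}. The new point is their construction for arbitrary groups. The method gives no control of the ring $R$. The level $N$ is probably not optimal, but it cannot be lowered below $n-1$ (Remark \ref{level}).

Given a local action, we put $L=k((t))$ and $K=L^G$. The \emph{tame character} $\theta:G\to k^\times$ is defined by $\sigma t\equiv\theta(\sigma)t \bmod t^2$. Its kernel $P$ is the Sylow $p$-subgroup of $G$, and $\sigma$ acts on $\tg$ by $\theta(\sigma)^{-1}$. A \emph{$\theta$-cocycle} with values in a $k[G]$-module is a map $\sigma\mapsto f_\sigma$ such that
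\[f_{\sigma\tau}=f_\sigma+\theta(\sigma)^{-1}\sigma(f_\tau).\]
The coboundaries are the maps $(\partial y)_\sigma=\theta(\sigma)^{-1}\sigma y-y$. Thus $Z^1(H,\tg)$ is the space of $\theta$-cocycles of $H$ with values in $k$.

\section{Deformations of local actions and additive cocycles}

\subsection{Fixed points and germs}
We use three published results. They hold over any algebraically closed field of characteristic $p$.
\begin{itemize}
\item[(a)] Every local action of a cyclic group lifts \cite{OW,Po}.
\item[(b)] A smooth projective curve with a faithful action of a finite group lifts to characteristic zero, together with the action, if the local actions of all stabilizers lift (\cite{GM1,BM}; see \cite[Theorem 3.1]{O2}).
\item[(c)] Every local action of $G$ is the completion, at a fixed point $y$, of an action on a smooth projective connected curve $Y$ whose other stabilizers have order prime to $p$ \cite[Theorem 1.4.1]{Ka}.
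\end{itemize}

Let $A=k[[s_1,\dots,s_d]]$, with maximal ideal $\mathfrak m$, and let $\Omega$ be an algebraic closure of its field of fractions. A \emph{deformation} over $A$ of a local action is an action of $G$ on $A[[t]]$ by $A$-automorphisms which reduces to the given one.

For $\sigma\ne1$, the series $\sigma t-t$ is a unit times a distinguished polynomial. The roots of this polynomial in $\Omega$ are the \emph{fixed points} of $\sigma$. If $b$ is one of them, Weierstrass division gives a homomorphism $A[[t]]\to\Omega[[t-b]]$. The kernel of evaluation at $b$ is a prime $\mathfrak p$ of height one. The stabilizer
\[G_b=\{\sigma\in G:\ \sigma t-t\in\mathfrak p\}\]
acts faithfully on $\Omega[[t-b]]$. This local action over $\Omega$ is the \emph{germ} of the deformation at $b$.

\subsection{Specialization}
The next principle is due to Pop \cite{Po}; see also \cite{O1}. We recall its proof.

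\begin{prop}\label{spec}
If a local action has a deformation all of whose germs lift, then it lifts.
\end{prop}
\begin{proof}
Take $(Y,y)$ as in (c). Since $H^1(G,L\frac{d}{dt})=0$, the actions of $G$ on the rings $(A/\mathfrak m^j)((t))$ are conjugate to the constant ones, compatibly in $j$. We may therefore glue the given deformation to the constant deformation of $Y\setminus\{y\}$, as in \cite[\S3]{BM}. Grothendieck's existence theorem gives a smooth projective curve $\mathcal Y$ over $A$ with an action of $G$, whose completion at $y$ is the given deformation.

A ramification point of $\mathcal Y_\Omega$ either specializes to $y$ or is tame. By (a) and (b), $\mathcal Y_\Omega$ lifts with its action over a finite extension of $W(\Omega)$.

Smooth proper curves with an action of $G$ form an algebraic stack locally of finite type over $W(k)$. The point $\mathcal Y_\Omega$ lies in the closure of its generic fibre, and hence so does $Y$. In a smooth chart, the complete local ring at a closed point above $Y$ thus has a quotient which is a one-dimensional domain of characteristic zero. Over the normalization of this quotient, $Y$ lifts with its action. It remains to complete at $y$.
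\end{proof}

\subsection{Cocycles of permutation type}
In this subsection $G$ has a local action on $B=k[[T]]$, and $\theta:G\to k^\times$ is any character. It is trivial on $P$.

\begin{defn}
A $\theta$-cocycle $f$ with values in $B$ is \emph{of permutation type} if there are a finite $G$-set $E$, a $\theta$-cocycle $\xi_\sigma=\sum_e\xi_\sigma(e)[e]$ with values in $k[E]$, and an equivariant map $e\mapsto a_e$ from $E$ to $B$, such that
\[f_\sigma=\sum_{e\in E}\xi_\sigma(e)\,a_e .\]
\end{defn}

These cocycles form a $k$-vector space, as one sees by taking disjoint unions of $G$-sets. This space contains the coboundaries: take $E=G$. If $\theta=1$, it is stable under $f\mapsto f^p$.

We use Shapiro's lemma in the following form. If $E=G/H$ with base point $e_0$, then sending $\xi$ to the map $H\ni\sigma\mapsto\xi_\sigma(e_0)$ identifies the classes of $\theta$-cocycles with values in $k[E]$ with $H^1(H,\theta^{-1})$.

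\begin{lem}\label{sylow}
If the restriction of a $\theta$-cocycle $f$ to $P$ is of permutation type, then so is $f$.
\end{lem}
\begin{proof}
Let $(E,\xi,a)$ be the data for $P$. Extend $a$ to a $G$-equivariant map on $E'=G\times^PE$, and regard $\xi$ as having values in $k[E']$. Then $a$ sends the corestriction of $\xi$ to the class of $[G:P]f$, and $[G:P]$ is invertible in $k$.
\end{proof}

\begin{prop}\label{frob}
Let $|P|=p^n$ and $r=n(n+1)/2$. For every $\varphi\in Z^1(P,B)$, the cocycle $\varphi^{p^r}$ is of permutation type.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Refine the lower ramification filtration to a central series
\[P=P_0\supset P_1\supset\dots\supset P_n=1\]
with quotients of order $p$. The function $\ord(\sigma T-T)$ has a constant value $i_j$ on $P_{j-1}\setminus P_j$, and $i_1\le\dots\le i_n$. Let $z$ generate the central subgroup $Z=P_{n-1}$.

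Put $a=\prod_{\sigma\in P}\sigma(\varphi_z)\in B^P$. From $\varphi_{\sigma z}=\varphi_{z\sigma}$ we get $\sigma\varphi_z-\varphi_z=z\varphi_\sigma-\varphi_\sigma\in T^{i_n}B$. Hence
\begin{equation}\label{norm}
a\equiv\varphi_z^{p^n}\mod T^{i_n}.
\end{equation}

Let $j\le n-1$ be the smallest index for which there is a homomorphism $\chi:P_j\to\mathbb F_p$ with $\chi(z)=1$. We claim that
\[a=\sum_{\sigma\in P/P_j}\sigma b\quad\text{for some }b\in B^{P_j}.\]
This is clear if $j=0$. If $j>0$, the group $P_{j-1}$ acts trivially on $B/T^{i_j}$, so $\varphi$ induces a homomorphism $P_{j-1}\to B/T^{i_j}$. By the minimality of $j$, this homomorphism kills $z$. Hence $\ord a\ge p^ni_j$. On the other hand, by \cite[IV, \S1]{Se} the different $\mathfrak D$ of $B^{P_j}/B^P$ has $T$-adic order
\[\sum_{\sigma\notin P_j}\ord(\sigma T-T)\le p^ni_j.\]
So $a\in\mathfrak D$. We take $b=a\alpha$, where $\alpha\in\mathfrak D^{-1}$ has trace $1$. This proves the claim.

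Let $\xi$ be a cocycle with values in $k[P/P_j]$ which corresponds to $\chi$ under Shapiro's lemma. As $z$ is central and acts trivially on $P/P_j$, the vector $\xi_z$ is $P$-invariant. All its coefficients are therefore equal to $\chi(z)=1$. Together with the map $\sigma P_j\mapsto\sigma b$, the cocycle $\xi$ defines a cocycle $\psi$ of permutation type with $\psi_z=a$.

By \eqref{norm}, the cocycle $\varphi'=\varphi^{p^n}-\psi$ satisfies $\ord\varphi'_z\ge i_n$. By Hilbert's Theorem 90, $\varphi'_z=zc-c$ for some $c\in k((T))$. Subtracting $Z$-invariant elements, we may assume that either $c\in B$, or $\ord c$ is negative and prime to $p$. In the second case $\ord(zc-c)=\ord c+i_n-1<i_n$, which is impossible. Thus $c\in B$.

The cocycle $\varphi''=\varphi'-\partial c$ vanishes on $Z$, so it is a cocycle of $P/Z$ with values in $B^Z$. We now raise the equality
\[\varphi^{p^n}=\psi+\partial c+\varphi''\]
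to the power $p^{n(n-1)/2}$ and apply the induction hypothesis to $\varphi''$.
\end{proof}

\section{Frobenius-affine actions}

Let $N\ge1$ and $q=p^N$. For $x\in L\setminus L^q$, let $\nu_q(x)$ be the first exponent in $x$ which is not divisible by $q$. It is the maximum of $\ord(x-a^q)$ over $a\in L$, so it does not depend on the parameter.

\begin{defn}
A local action, or the extension $L/K$, is \emph{Frobenius-affine of level $N$} if $\nu_q(x)\equiv1\bmod q$ for some $x\in K\setminus L^q$. It is \emph{strict of level $N$} if there is a parameter $t$ such that
\[\sigma t=\theta(\sigma)(t+f_\sigma),\qquad f_\sigma\in k[[t^q]],\qquad\text{for all }\sigma\in G.\]
In that case $f=\partial t$ is a $\theta$-cocycle.
\end{defn}

\begin{prop}\label{normal}
{\rm(a)} A local action is Frobenius-affine of level $N$ if and only if $L^q+L^qt$ is stable under $G$ for some parameter $t$. One then has $\sigma t\in k[[t^q]]\,t+k[[t^q]]$ for all $\sigma$.

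{\rm(b)} If this holds and $|P|=p^n$ with $n<N$, the action is strict of level $N-n$.
\end{prop}
\begin{proof}
(a) If $\nu_q(x)\equiv1$, then $x=a^q+b^qt$ with $b\neq0$ and $t$ a suitable parameter. So $L^q+L^qt=L^q+L^qx$, and this space is stable if $x\in K$. Conversely, a stable space $L^q+L^qt$ has a basis of invariants, by Galois descent. One element of this basis has the form $a^q+b^qt$ with $b\ne0$. The last assertion holds because $1,t,\dots,t^{q-1}$ is a basis of $k[[t]]$ over $k[[t^q]]$.

(b) Write $\sigma t=\theta(\sigma)u_\sigma t+b_\sigma$ with $u_\sigma,b_\sigma\in k[[t^q]]$. Then $u$ is a multiplicative cocycle with values in $1+t^qk[[t^q]]$. It is the $p^n$-th power of a cocycle with values in $U=1+t^{q'}k[[t^{q'}]]$, where $q'=p^{N-n}$. Since $U$ is a $\mathbb Z_p$-module, $H^1(G,U)$ is killed by $p^n$. Hence $u_\sigma=\sigma w/w$ for some $w\in U$, and $t/w$ is the required parameter.
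\end{proof}

We now show that the definition places no restriction on the group. Towers of a similar kind are used by Elder and Keating \cite{EK} to construct Galois scaffolds.

\begin{prop}\label{exist}
Let $G$ be a finite group and let $\theta:G\to k^\times$ be a character whose kernel $P$ is a $p$-group. For every $N$, the group $G$ has a local action with tame character $\theta$ which is strict of level $N$.
\end{prop}
\begin{proof}
We use induction on $|P|$. If $P=1$, put $\sigma t=\theta(\sigma)t$. Otherwise let $Z$ be the $p$-torsion of the centre of $P$, and put $d=|Z|$ and $\bar G=G/Z$. By induction, $\bar G$ acts faithfully on $\bar L=k((w))$ by
\[\sigma w=\theta(\sigma)^d\,(w+g_\sigma^{qd}),\qquad g_\sigma\in wk[[w]].\]
Here $g$ is a $\theta^{1/q}$-cocycle. Let $K=k((x))$ be the field of invariants.

Any twist of $\bar L$ by a character is isomorphic to $K[\bar G]$, by Hilbert's Theorem 90 and the normal basis theorem. It is therefore cohomologically trivial, and it contains a copy of the $\bar G$-module $Z$. By the inflation--restriction sequence, there is a $\theta^{1/q}$-cocycle $c:G\to\bar L$ which is injective on $Z$. For $M$ large, put
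\[f=(g+x^Mc)^q,\qquad \Pi(X)=\prod_{z\in Z}(X+f_z).\]
Then $f$ is a $\theta$-cocycle with values in $w^qk[[w^q]]$, and $\Pi$ is additive. Since $\sigma f_z=\theta(\sigma)f_{\sigma z\sigma^{-1}}$, we have
\begin{equation}\label{equiv}
(\sigma\Pi)(\theta(\sigma)X)=\theta(\sigma)^d\,\Pi(X).
\end{equation}
Hence $\Pi(f)$ is a $\theta^d$-cocycle. It vanishes on $Z$, and it tends to $g^{qd}$ as $M\to\infty$.

The coboundary map from $\bar L$ to the $\theta^d$-cocycles of $\bar G$ is $K$-linear and surjective, hence open. For $M$ large there is therefore a parameter $w'$ of $\bar L$, close to $w$, such that $\sigma w'=\theta(\sigma)^d(w'+\Pi(f_\sigma))$.

The equation $\Pi(t)=w'$ is an Eisenstein equation over $k[[w]]$, so it defines an extension $k[[t]]$. By \eqref{equiv} and the cocycle relation, the formula $\sigma t=\theta(\sigma)(t+f_\sigma)$ extends the action of $G$ to $k[[t]]$. This action is faithful because $f$ is injective on $Z$.
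\end{proof}

\section{Lifting of Frobenius-affine actions}

\subsection{The tangent line of a liftable action}
\begin{prop}\label{nec}
Every local action which lifts satisfies $[T]$.
\end{prop}
\begin{proof}
Take a lift over $R$, with uniformizer $\pi$, and a subgroup $H$ with $H^1(H,\tg)=0$. The group $H$ acts on the set $\pi R$ of $R$-points of the disc.

Suppose that $b\in\pi R$ is fixed modulo $\pi^j$; for $j=1$ any $b$ will do. Then $\sigma\mapsto\pi^{-j}(\sigma b-b)\bmod\pi$ is a cocycle with values in $\tg$. It is a coboundary, so some point $b+\pi^jc$ is fixed modulo $\pi^{j+1}$. In the limit we obtain a point fixed by $H$. In characteristic zero, $H$ acts faithfully on the tangent line at this point, so $H$ is cyclic.
\end{proof}

Condition $[T]$ depends only on the pair $(G,\theta)$. Indeed $H^1(H,\tg)$ is the space of homomorphisms $\chi:H\cap P\to k$ such that $\chi(\tau\sigma\tau^{-1})=\theta(\tau)^{-1}\chi(\sigma)$ for all $\tau\in H$. In particular $[T]$ holds for all $p$-groups.

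\subsection{Lifting theorem}
\begin{thm}\label{main}
Consider a local action of $G$, and put $|P|=p^n$ and $r=n(n+1)/2$. Suppose that the action is Frobenius-affine of level $(n+1)(n+2)/2$, or only that it is strict of level $r+1$. The following conditions are equivalent.
\begin{itemize}
\item[(i)] The action lifts.
\item[(ii)] It satisfies $[T]$.
\item[(iii)] It has a deformation all of whose stabilizers $G_b$ are cyclic.
\end{itemize}
\end{thm}

Since $(n+1)(n+2)/2=r+1+n$, the first hypothesis implies the second, by Proposition \ref{normal}. We have just seen that (i) implies (ii). Proposition \ref{spec} and the cyclic case show that (iii) implies (i). It remains to construct a deformation as in (iii) when $[T]$ holds.

\subsection{Construction of a deformation}
Put $T=t^p$ and write $\sigma t=\theta(\sigma)(t+f_\sigma)$. The values of $f$ are $p^r$-th powers in $k[[T]]$. By Proposition \ref{frob} and Lemma \ref{sylow}, applied to $k[[T]]$, the cocycle $f$ is of permutation type:
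\[f_\sigma=\sum_{e\in E}\xi_\sigma(e)a_e,\qquad a_e\in k[[T]].\]
Let $e_1,\dots,e_l$ represent the orbits of $E$, and let $H_i$ be the stabilizer of $e_i$. We may add orbits on which $a$ is zero. By Shapiro's lemma, we may therefore assume:
\begin{itemize}
\item[(S)] For each subgroup $H$, the cocycles $\sigma\mapsto\xi_\sigma(e_i)$ with $H_i=H$ generate $H^1(H,\tg)$.
\end{itemize}

The element $a_{e_i}$ is invariant under $H_i$. It is thus equal to $\alpha_i^0(\prod_{h\in H_i}hT)$ for some $\alpha_i^0\in k[[X]]$. Put
\[A=k[[\,s_{ij}:\ 1\le i\le l,\ 0\le j<|G|\,]],\qquad \alpha_i(X)=\alpha_i^0(X)+\sum_js_{ij}X^j.\]

Let $A'$ be $A$ or one of the rings $A_\nu=A/\mathfrak m^\nu$. Let $\rho$ be \emph{any} action of $G$ on $A'[[T]]$ by $A'$-automorphisms which reduces to the given action on $k[[T]]$. For $e\in Ge_i$, put $x_e=\prod_{\tau e_i=e}\rho(\tau)T$, and define
\[\Phi(\rho)_\sigma=\sum_i\ \sum_{e\in Ge_i}\xi_\sigma(e)\,\alpha_i(x_e).\]
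The map $e\mapsto x_e$ is equivariant. Hence $\Phi(\rho)$ is a $\theta$-cocycle for the action $\rho$, and it reduces to $f$.

\begin{prop}\label{constr}
There is a deformation over $A$ whose restriction $\rho$ to $A[[T]]$ satisfies
\begin{equation}\label{fix}
\sigma t=\theta(\sigma)\bigl(t+\Phi(\rho)_\sigma\bigr)\qquad\text{for all }\sigma\in G.
\end{equation}
\end{prop}
\begin{proof}
We construct compatible actions on the rings $A_\nu[[t]]$ satisfying \eqref{fix}. For $\nu=1$ we take the given action.

Suppose that the action on $A_\nu[[t]]$ has been constructed. Raising any lift to the $p$-th power defines a ring homomorphism $A_\nu\to A_{\nu+1}$. Apply this homomorphism to the coefficients of the series $\sigma t$, and rename the variable $T$. We obtain an action $\rho'$ of $G$ on $A_{\nu+1}[[T]]$. By construction, $\rho'(\sigma)T$ is the $p$-th power of any lift of $\sigma t$ to $A_{\nu+1}[[t]]$. In particular $\rho'$ lifts the action on $A_\nu[[T]]$.

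Define an automorphism $\sigma$ of $A_{\nu+1}[[t]]$ by $\sigma t=\theta(\sigma)(t+\Phi(\rho')_\sigma)$. It lifts the previous one, so it acts on $A_{\nu+1}[[T]]$ as $\rho'(\sigma)$. Since $\Phi(\rho')$ has values in this subring and is a cocycle for $\rho'$, we get
\[\sigma(\tau t)=\theta(\sigma\tau)\bigl(t+\Phi(\rho')_\sigma+\theta(\sigma)^{-1}\rho'(\sigma)\Phi(\rho')_\tau\bigr)=(\sigma\tau)t .\]
This gives the action on $A_{\nu+1}[[t]]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Assume $[T]$, and take the deformation of Proposition \ref{constr}. Let $b$ be a fixed point, with prime ideal $\mathfrak p$ and stabilizer $H$. We must show that $H$ is cyclic.

Let $D$ run through the derivations $\partial/\partial t$ and $\partial/\partial s_{ij}$ of $A[[t]]$. Let $\mathcal V$ be the $\Omega$-vector space of functions on $H$ spanned by the functions
\[\sigma\longmapsto\theta(\sigma)^{-1}\bigl(D(\sigma t-t)\bigr)(b).\]
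We estimate its dimension in two ways.

The ring $A[[t]]$ is factorial, so $\mathfrak p$ has a generator $\varpi$. For $\sigma\in H$ write $\sigma t-t=\varpi g_\sigma$. Then $D(\sigma t-t)\equiv D(\varpi)g_\sigma \bmod\mathfrak p$. Hence $\dim\mathcal V\le1$.

On the other hand, each $x_e$ is a $p$-th power in $A[[t]]$, and so is killed by $D$. By \eqref{fix}, the space $\mathcal V$ contains the functions
\[\sigma\mapsto1-\theta(\sigma)^{-1}\qquad\text{and}\qquad\sigma\mapsto\sum_{e\in Ge_i}\xi_\sigma(e)\,x_e(b)^j\quad(0\le j<|G|).\]

Take $i$ with $H_i=H$. We claim that $x_e(b)\ne x_{e_i}(b)$ when $e=\tau e_i$ differs from $e_i$. Put $y=\prod_{h\in H}ht$, so that $x_{e_i}=y^p$ and $x_e=(\tau y)^p$. By Weierstrass division, $A[[t]]$ is free of rank $|H|$ over the normal ring $A[[y]]$. Hence $A[[t]]^H=A[[y]]$. If $\tau y\equiv y\bmod\mathfrak p$, then $\tau c\equiv c$ for every $H$-invariant $c$, and so
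\[\prod_{h\in H}(X-\tau ht)\equiv\prod_{h\in H}(X-ht)\equiv(X-t)^{|H|}\mod\mathfrak p .\]
This gives $\tau t\equiv t$, that is, $\tau\in H$. The claim follows.

There is thus a polynomial over $\Omega$ of degree less than $|G|$ which takes the value $1$ at $x_{e_i}(b)$ and vanishes at the other $x_e(b)$, $e\in Ge_i$. Consequently $\mathcal V$ contains $\sigma\mapsto\xi_\sigma(e_i)$. It also contains the coboundaries. By (S), it contains $Z^1(H,\tg)$, and therefore
\[\dim_kZ^1(H,\tg)\le1 .\]

If $\theta$ is trivial on $H$, then $H$ is a $p$-group with $\dim\Hom(H,k)\le1$, so it is cyclic. Otherwise the coboundaries form a line, so $H^1(H,\tg)=0$, and $H$ is cyclic by $[T]$. \qed

\begin{rem}
Combining the theorem with Propositions \ref{exist} and \ref{nec}, we see that a pair $(G,\theta)$ as in Proposition \ref{exist} comes from at least one liftable local action if and only if it satisfies $[T]$. For elementary abelian $p$-groups this is Matignon's theorem \cite{Ma}.
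\end{rem}

\subsection{An example}\label{ex}
Let $V\subset k$ be an additive subgroup of order $p^n>1$, and let $m\ge1$ be prime to $p$. The group $V$ acts on $k[[t]]$ by
\[\sigma_a t=t\,(1+at^m)^{-1/m},\qquad\text{that is,}\qquad\sigma_a(t^{-m})=t^{-m}+a .\]
Let $\zeta$ be a root of unity of order $e$ prime to $m$, with $\zeta^mV=V$. Adjoining $t\mapsto\zeta t$, we obtain a local action of $G=V\rtimes\mu_e$, in which $\zeta$ conjugates $\sigma_a$ to $\sigma_{\zeta^ma}$.

If $q=p^N$ divides $m+1$, then $L^q+L^qt=L^q+L^qt^{-m}$ is stable under $G$. So the action is Frobenius-affine of level $N$. The eigenvalues of $\zeta$ on $V\otimes_{\mathbb F_p}k$, and on $V'\otimes_{\mathbb F_p}k$ for any stable subgroup $V'\neq0$, are the $\zeta^{mp^j}$. The same applies to the powers of $\zeta$. Theorem \ref{main} therefore gives the following result.

\begin{cor}
Suppose that $p^{(n+1)(n+2)/2}$ divides $m+1$. This action of $V\rtimes\mu_e$ lifts if and only if $-m$ is congruent to a power of $p$ modulo $e$.
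\end{cor}

\begin{rem}\label{level}
Take $e=1$. In a lift, an element $\sigma\ne1$ has $m+1$ geometric fixed points, and $V/\langle\sigma\rangle$ permutes them freely. So $p^{n-1}$ divides $m+1$; this is Bertin's obstruction \cite{Be}. For $n\ge3$ and $m+1=p^{n-2}$, we thus obtain a Frobenius-affine action of level $n-2$ which does not lift.
\end{rem}

\section{Central extensions of large conductor}

In this part $G$ has order $p^n$ with $n\ge2$, and $Z=\langle z\rangle$ is a central subgroup of order $p$. We put
\[\bar G=G/Z,\qquad r=n(n+1)/2,\qquad q=p^{r+1},\qquad N=(n+1)(n+2)/2 .\]
Note that $p^N\ge p^2q$. The valuation $v$ of $K=k((x))$ and of its finite extensions is normalized by $v(x)=1$. We write $\delta(L)$ for the valuation of the different of $L/K$.

\begin{thm}\label{top}
Let $L/K$ be a Galois extension with group $G$, and let $\bar L=L^Z$. Suppose that $\bar L/K$ is Frobenius-affine of level $N$ and that $\delta(L)\ge10\,p^N\delta(\bar L)$. Then the action of $G$ on the ring of integers of $L$ lifts.
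\end{thm}

\subsection{Artin--Schreier equations}
The \emph{conductor} of an equation $y^p-y=\phi$ over $k((w))$ is the least pole order of the elements $\phi+c^p-c$. It is zero or prime to $p$. If the conductor is $m>0$, the different has exponent $(p-1)(m+1)$. Replacing repeatedly each monomial $c^pw^{-pl}$ by $cw^{-l}$ gives the following lemma.

\begin{lem}\label{AS}
Suppose that $\phi$ has a pole of order at most $i$, and that $d\phi/dw$ has a pole of order $j$. Then $m\le\max(j-1,i/p)$, and $m=j-1$ if $j-1>i/p$.
\end{lem}

Put $\delta=\delta(\bar L)$. The field $\bar L$ contains an element of trace $1$ and valuation $\ge-\delta$. Consequently a cocycle of $\bar G$ in $\bar L$, of positive degree and valuation $\ge-\mu$, is the coboundary of a cochain of valuation $\ge-\mu-\delta$.

By Proposition \ref{normal}, $\bar L/K$ is strict of level $N-(n-1)=r+2$. So $\bar L$ has a parameter $w$ such that $\partial w$ is the $pq$-th power of an integral cocycle. Hence
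\begin{equation}\label{w}
w=x_0+y_0^{pq},\qquad x_0\in K,\quad y_0\in\bar L,\quad v(y_0)\ge-\delta .
\end{equation}
Since $dw=dx_0$, we have $v(dx_0/dx)=-\delta$. In particular $\delta$ is a positive integer.

Next, the $2$-cocycle of $\bar G$ with values in $\mathbb F_p$ which defines $G$ is a coboundary in $\bar L$. This gives a cocycle $c:G\to\bar L$ with $c_z=1$ and $v(c)\ge-\delta$. The cocycle $c^p-c$ vanishes on $Z$, so it equals $\partial F_0$ for some $F_0\in\bar L$ with $v(F_0)\ge-(p+1)\delta$. Put $F=F_0^q$. For $h\in K$, define a $G$-Galois algebra $L_h=\bar L[y]$ by
\[y^p-y=F+h,\qquad\sigma y=y+c_\sigma^q .\]
By Hilbert's Theorem 90, the given field $L$ contains an element $y$ with $\partial y=c^q$. So $L=L_{h_0}$ for some $h_0\in K$. Changing $y$ by an element of $K$, we may assume that the pole order $u$ of $h_0$ is zero or prime to $p$.

\begin{lem}\label{big}
We have $u\ge9p^N\delta$ and $\delta(L)=\delta+(1-\frac1p)(u+1-\delta)$.
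\end{lem}
\begin{proof}
If $m$ is the conductor of $L/\bar L$, then $\delta(L)=\delta+(p-1)(m+1)/p^n$. Suppose that $u<9p^N\delta$. Then $v(F+h_0)>-9p^N\delta$, so $m+1\le9p^{n-1}p^N\delta$. This gives $\delta(L)<10p^N\delta$, contrary to the hypothesis.

It follows that $F+h_0$ has a pole of order $p^{n-1}u$ in $\bar L$. Its derivative with respect to $w$ has a pole of order $p^{n-1}(u+1-\delta)$. By Lemma \ref{AS}, the latter number equals $m+1$.
\end{proof}

Put $h^*=x_0/x^{2pq\delta}$ and $e=(2pq+1)\delta$. Then $v(h^*)\ge-3pq\delta$, and $dh^*/dx$ has a pole of order $e$.

\begin{lem}\label{model}
Let $\Omega\supset k$ be algebraically closed and let $\mu\in\Omega^\times$. Over $\Omega((x))$, the algebra $L_{\mu h^*}$ is a field, it is strict of level $r+1$, and $\delta(L_{\mu h^*})=\delta+(1-\frac1p)(e-\delta)$.
\end{lem}
\begin{proof}
Write $\mu h^*=x_0/\varepsilon^{pq}$, where $\varepsilon$ is a constant multiple of $x^{2\delta}$. Put $t=\varepsilon^qy+y_0^q$. By \eqref{w},
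\[t^p-\varepsilon^{(p-1)q}\,t=w+\varepsilon^{pq}F-\varepsilon^{(p-1)q}y_0^q .\]
The last two terms have valuation at least $q\delta>v(w)$. This is therefore an Eisenstein equation over $\Omega((w))$. So $t$ is a parameter, and the relative different has valuation $2(p-1)q\delta=(1-\frac1p)(e-\delta)$. Finally $\sigma t-t=(\varepsilon c_\sigma+\sigma y_0-y_0)^q$.
\end{proof}

\subsection{Proof of Theorem \ref{top}}
We keep $\bar L$ fixed and deform $h_0$ so that the germ at the origin becomes one of the extensions of Lemma \ref{model}. The rest of the conductor moves to points with stabilizer contained in $Z$. This is a variant of Pop's splitting of conductors \cite{Po}, in which the whole polar part at the origin is prescribed.

Put $a=3q\delta$ and $\gamma=pa-e\ge0$. Then $h^*=W^*/x^{pa}$ with $W^*\in k[[x]]$, and $dW^*/dx=x^\gamma U$ for a unit $U$. By Lemma \ref{big} we have $u\ge3p^2a$, so there is an integer $b$ with
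\[\frac{u+pa+a+1}{p}\le b\le\frac{u+1-2a}{p-1}.\]
Define $W_0$, $D_0$ and $V_0$ by
\[W_0=x^{pb}h_0,\qquad dW_0/dx=x^\gamma D_0,\qquad D_0V_0=x^{b-a}.\]
We have $v(D_0)=pb-u-1-\gamma$. The bounds on $b$ give $v(W_0)\ge pa$, $v(D_0)\ge a$ and $v(V_0)\ge a$. Moreover
\begin{equation}\label{count}
e+(p-1)v(D_0)+p\,v(V_0)=u+1 .
\end{equation}

Now define elements of $k[[s,x]]$ by
\[W=W_0+s^pW^*,\qquad D=D_0+s^pU,\qquad V=V_0+s/U,\]
and put $h=W/(x^aDV)^p$. This function has three properties.
\begin{itemize}
\item It reduces to $h_0$ modulo $s$.
\item Since $DV\equiv s^{p+1}\bmod x^a$ and $W\equiv s^pW^*\bmod x^{pa}$, we have $h\equiv s^{-p^2}h^*$ modulo $k((s))[[x]]$.
\item Since $\partial W/\partial x=x^\gamma D$, we have $\partial h/\partial x=1/(x^eD^{p-1}V^p)$.
\end{itemize}

Let $\mathcal O=k[[\pi]]$ be a finite extension of $k[[s]]$. We take it so large that the points of $\Spec\mathcal O[[w]][1/\pi]$ above the zeros of $DV$ are rational, and that at each pole of $F+h$ the Artin--Schreier equation can be put in reduced form over $\mathcal O[1/\pi]$. The second condition requires only finitely many $p$-th roots.

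Let $\mathcal B$ be the normalization of $\mathcal O[[w]]$ in the extension $y^p-y=F+h$, with the action of $G$ given by $\sigma y=y+c_\sigma^q$. It is normal of dimension two, hence free over $\mathcal O[[x]]$. At the generic point of $\pi=0$ it is \'etale over $\mathcal O[[x]]$, with fibre $L$. So $\mathcal B/\pi$ is an order in $L$. By Weierstrass preparation, the valuation of its discriminant is the sum of the discriminant exponents at the points of the generic fibre. We estimate these.

At $x=0$, the germ is the extension of Lemma \ref{model} with $\mu=s^{-p^2}$. Its contribution is $p^n\bigl(\delta+(1-\frac1p)(e-\delta)\bigr)$.

Every other branch point is a zero of $DV$, and the $\bar G$-cover is \'etale above it. Let $\mu_1$ and $\mu_2$ be its multiplicities in $D$ and $V$, and put $j=(p-1)\mu_1+p\mu_2$. By Lemma \ref{AS}, the conductor there satisfies $m\le\max(j-1,\mu_1+\mu_2)$. This gives $m\le j-1$, except possibly when $p=2$ and $\mu_2=0$. In that case $j$ is even, being the pole order of a derivative, while $m$ is odd or zero. So again $m\le j-1$. The contribution of the point is therefore at most $p^n(1-\frac1p)j$.

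By \eqref{count} and Lemma \ref{big}, the sum of all contributions is at most $p^n\delta(L)$. This is the valuation of the discriminant of the maximal order of $L$. Hence $\mathcal B/\pi$ is the maximal order, and $\mathcal B=\mathcal O[[t]]$ is a deformation of the given action.

Its germ above $x=0$ lifts, by Lemma \ref{model} and Theorem \ref{main}. Its other germs are cyclic. Proposition \ref{spec} completes the proof. \qed

\subsection{Groups of order $p^2$ and $p^3$}
An extension of degree $p$ and conductor $m$ is of the type considered in \S\ref{ex}. It is thus Frobenius-affine of level $N$ as soon as $p^N$ divides $m+1$. For $n=2$, the hypotheses of Theorem \ref{top} can therefore be checked on the ramification breaks.

\begin{cor}
Every local action of $(\mathbb Z/p)^2$ whose upper breaks $m_1<m_2$ satisfy $p^6\mid m_1+1$ and $m_2+1\ge10p^6(m_1+1)$ lifts.
\end{cor}
\begin{proof}
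Let $\bar L$ be the subextension of conductor $m_1$. Then $\delta(\bar L)=(1-\frac1p)(m_1+1)$ and $\delta(L)\ge(1-\frac1p)(m_2+1)$.
\end{proof}

For a non-abelian example, consider the extension $L$ of $k((x))$ defined by
\[X^{p^2}-X=x^{-m},\qquad Y^p+Y=X^{p+1}+h,\qquad h\in k((x)).\]
Its group consists of the maps $(X,Y)\mapsto(X+c,\ Y+c^pX+d)$ with $c\in\mathbb F_{p^2}$ and $d^p+d=c^{p+1}$. This is the quaternion group if $p=2$, and the Heisenberg group of order $p^3$ otherwise.

\begin{cor}
If $p^{10}$ divides $m+1$, this extension lifts for every $h$ whose pole order $u$ is prime to $p$ and at least $20p^{10}(m+1)$.
\end{cor}
\begin{proof}
The subextension $\bar L$ generated by $X$ is Frobenius-affine of level $10$ by \S\ref{ex}, and $\delta=\delta(\bar L)<m+1$. Lemma \ref{AS} gives $\delta(L)=\delta+(1-\frac1p)(u+1-\delta)\ge u/2$. So Theorem \ref{top} applies.
\end{proof}

\end{document}
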